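\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\cc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\A}{\mathbb A}
\newcommand{\FR}{\mathbf{Fr}}
\newcommand{\nis}{\mathrm{nis}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\wt}{\widetilde}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem*{quest}{Question}

\begin{document}

\title{Framed motives over an arbitrary base scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Voevodsky's framed correspondences compute the infinite loop spectrum of the motivic suspension spectrum of any smooth scheme over any quasi-compact quasi-separated base. One sheafifies them in the cdh topology and then takes the Suslin complex. This extends the motivic Segal theorem of Garkusha and Panin, with integral coefficients, from fields to all such bases. The comparison holds at each finite level of framing, which in characteristic zero also gives a model for finitely iterated $\bb P^1$-loop spectra. Finally, we show that the cdh topology cannot be replaced by the Nisnevich topology, already over the affine plane.
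\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Voevodsky~\cite{V1} introduced framed correspondences in order to find a formula for morphisms between suspension spectra in the stable motivic homotopy category. Garkusha and Panin~\cite{GP} found such a formula over infinite perfect fields, at first of characteristic different from $2$. Stable framed correspondences to a smooth variety $Y$ give a presheaf of $S^1$-spectra $\FR(Y)$, whose Suslin complex $M_{fr}(Y)=C_*\FR(Y)$ is the framed motive of $Y$. They prove that the Nisnevich sheafification of $M_{fr}(Y)$ is the infinite loop spectrum of $\Sigma^\infty_TY_+$. Their proof rests on strict homotopy invariance, the cancellation theorem~\cite{AGP} and the cone theorem~\cite{GNP}.

The result has since been extended to characteristic $2$~\cite{DP}, to finite fields~\cite{DK,EHKSY} and to imperfect fields (see~\cite{Dr1}, and~\cite{Ga} with the characteristic inverted). Over a general base $B$, Hoyois~\cite{Ho} proved that framed motivic spectra are equivalent to motivic spectra, but this does not compute infinite loop spaces. The strongest computations known to us are due to Druzhinin, Kolderup and {\O}stv{\ae}r~\cite{DKO,Dr2}. They concern one-dimensional bases, and the answer still contains a colimit of iterated $\bb G_m$-loop spaces. It is also shown in~\cite{DKO} that the formula of~\cite{GP}, read literally, fails over bases of positive dimension.

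In this paper we prove a formula which {\it holds over every quasi-compact quasi-separated base and contains no $\bb G_m$-loops}. For smooth $B$-schemes $X,Y$ and $i\in\bb Z$ it reads
\begin{equation}\label{formula}
SH(B)(\Sigma^\infty_TX_+,\Sigma^\infty_TY_+[i])\cong\pi_{-i}\,\bigl|R\Gamma_{\cdh}(X\times\Delta^\bullet,\FR(Y))\bigr|.
\end{equation}
It follows from Theorem~\ref{main}, which gives an explicit $\Omega$-spectrum replacing $\Sigma^\infty_TY_+$. No primes are inverted and no resolution of singularities is used. The proof does not use the results over fields quoted above. Cancellation and the cone theorem for the cdh framed motives come out as consequences. The comparison holds separately for framed correspondences of each level $n$. In characteristic zero this yields a model for $n$-fold $T$-loops in the usual Nisnevich setting (Theorem~\ref{finite}).

One would like to have \eqref{formula} with Nisnevich cohomology. Theorem~\ref{false} shows that {\it this is false}. It fails for an \'etale scheme over $\A^2_{\bb C}$, and for the sphere spectrum over a normal surface. We do not settle the Nisnevich version over one-dimensional bases.

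The proof of \eqref{formula} has three steps. First, $n$-fold $T$-loops are replaced by sections over $\A^n_X$ with support finite over $X$. Second, maps to $Y\times\A^n$ are moved until their zero loci are quasi-finite over $X$. Third, if $X$ is the spectrum of a henselian valuation ring, then such zero loci have quasi-finite closure. The cohomology then splits into contributions of closed points, and these are the framed correspondences with connected support.

Several of the ideas come from earlier work. Moving cycles into quasi-finite position and then using the cdh topology is the strategy of Suslin~\cite{Su} and of Friedlander and Voevodsky~\cite{FV}. Perturbing by high powers of a coordinate goes back to~\cite{Su,V3}. Quasi-finite framed correspondences and the splitting by connected supports appear in~\cite{GNP}. The shape of \eqref{formula} is that of the description of $\A^1$-invariant motivic cohomology by Bachmann, Elmanto and Morrow~\cite[Theorem~1.1(9)]{BEM}. Scholze~\cite{Sc} proves cancellation over any base for Berkovich motives, using the arc topology. Our counterexample uses a surface singularity whose resolution contains a cycle of rational curves. Such cycles are a known source of negative $K$-groups~\cite{We}, and normal surface singularities also underlie Ayoub's counterexample to connectivity~\cite{Ay}. A counterexample to a cancellation theorem over a base scheme is reported in~\cite{Dr2}.

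Throughout, $B$ is a quasi-compact quasi-separated (qcqs) scheme. We write $Sch/B$ for the category of $B$-schemes of finite presentation and $Sm/B$ for the smooth ones. Products are taken over $B$. We use $\infty$-categories, and presheaves take values in spectra unless stated otherwise. The symbol $\Sigma^\infty$ denotes the $S^1$-suspension spectrum, and $T=\A^1/(\A^1-0)$.

\section{Framed correspondences over a base}\label{prelim}

Let $\tau$ be the Nisnevich or the cdh topology on $Sch/B$, and let $L_\tau$ be the sheafification. Put $C_*P=|P(-\times\Delta^\bullet)|$. A {\it $C_*$-equivalence\/} is a map inverted by $C_*$. We use the following standard facts.

\smallskip
(A) A presheaf is a $\tau$-sheaf if and only if it vanishes on $\emptyset$ and takes distinguished squares to cartesian squares~\cite[\S2.1]{EHIK}. Hence sheaves of spectra are closed under colimits and under $C_*$. It follows that $C_*L_\tau$ is the localization onto $\A^1$-invariant $\tau$-sheaves. It preserves colimits of presheaves, and it inverts $\tau$-local equivalences and $C_*$-equivalences.

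\smallskip
(B) We extend presheaves to all qcqs $B$-schemes by $P(\lim X_\alpha)=\colim P(X_\alpha)$, for cofiltered limits with affine transition maps. The extension commutes with $C_*$. It also commutes with $L_\tau$, because distinguished squares are stable under base change and descend to a finite stage~\cite[\S2.1]{EHIK}.

\smallskip
(C) Let $B$ be noetherian of finite dimension. Then the $\tau$-cohomological dimension of $X\in Sch/B$ is at most $\dim X$. Nisnevich local equivalences are detected on henselian local rings. Cdh-local equivalences are detected on henselian valuation rings. See \cite{MV,V4}, \cite[Theorem~B]{EHIK} and~\cite[Theorem~2.6]{GK}.

\smallskip
(D) Let $B$ be noetherian of finite dimension and $\cc E\in SH(B)$. Then the presheaf $X\mapsto\map_{SH(X)}(\mathbf 1_X,\cc E_X)$ is an $\A^1$-invariant cdh sheaf~\cite[Proposition~3.7]{Ci}.

\smallskip
A {\it smooth pair\/} $\cc Y=(Y,U)$ consists of $Y\in Sm/B$ and a quasi-compact open $U\subset Y$. We identify it with the pointed Nisnevich sheaf $Y_+/U_+$ on $Sch/B$, and we identify $Y$ with $(Y,\emptyset)$. Smooth pairs are closed under smash products.

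Let $\cc D_n(X)$ be the filtered poset of supports of closed subschemes of $\A^n_X$ which are finite and finitely presented over $X$. For $D\in\cc D_n(X)$ put $\Th(D)=\A^n_X/(\A^n_X-D)$.

A {\it framed correspondence of level $n$\/} from $X$ to $\cc Y$ is given by a support $Z\in\cc D_n(X)$, an \'etale neighbourhood $W$ of $Z$ in $\A^n_X$, and a map $(g,\varphi):W\to Y\times\A^n$ for which $Z$ is the preimage of $(Y-U)\times0$. The data are taken up to refinement of $W$. By Voevodsky's lemma (\cite[Section~3]{GP}, \cite[Appendix~A]{EHKSY}) the set of these correspondences is
\begin{equation}\label{voev}
Fr_n(X,\cc Y)=\colim_{D\in\cc D_n(X)}\Hom_{Shv_\bullet}(\Th(D),\cc Y\wedge T^n).
\end{equation}
Since $\Th(D)\wedge T=\Th(D\times0)$, smashing with $T$ gives the suspension map $Fr_n\to Fr_{n+1}$.

\begin{defs}
Let $\FR_n(\cc Y)=\{Fr_n(-,\cc Y\wedge S^m)\}_{m\geq0}$ be the presheaf of spectra associated with the $\Gamma$-space $K\mapsto Fr_n(-,\cc Y\wedge K)$. Put
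$$\FR(\cc Y)=\colim_n\FR_n(\cc Y),\qquad M^\tau_{fr}(\cc Y)=C_*L_\tau\FR(\cc Y).$$
\end{defs}

By (A), $M^\tau_{fr}(\cc Y)$ is the $\tau$-motivic localization of the framed motive $C_*\FR(\cc Y)$ of~\cite{GP}. The presheaves we want to compute are
$$E_n(\cc Y)=\Omega^n_TC_*L_{\nis}\Sigma^\infty(\cc Y\wedge T^n),\qquad E(\cc Y)=\colim_nE_n(\cc Y).$$
Restriction to $Sm/X$ commutes with $L_{\nis}$, $C_*$ and $\Omega_T$. So the usual formula for morphisms from a compact object in $SH(X)$~\cite[Section~5]{V2} gives
\begin{equation}\label{E}
E(\cc Y)(X)=\map_{SH(X)}(\mathbf 1_X,\Sigma^\infty_T\cc Y_X),\qquad X\in Sch/B.
\end{equation}
On $Sm/B$ this is the infinite loop spectrum of $\Sigma^\infty_T\cc Y$. Its zeroth space is the motivic space $\Omega^\infty_T\Sigma^\infty_T\cc Y$.

\section{Segal's theorem over a base scheme}

In Construction~\ref{kappa} we obtain from \eqref{voev} natural maps $\varkappa_n:\FR_n(\cc Y)\to E_n(\cc Y)$ which are compatible with suspension. Let $\varkappa:\FR(\cc Y)\to E(\cc Y)$ be their colimit. Smashing a correspondence with a section of $T$ gives structure maps $\FR(\cc Y)\wedge T\to\FR(\cc Y\wedge T)$, as in~\cite[Section~4]{GP}.

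\begin{thm}\label{main}
Let $B$ be a qcqs scheme and $\cc Y$ a smooth pair over $B$.
\begin{enumerate}
\item For every $n\geq0$ the map $C_*L_{\cdh}(\varkappa_n)$ is an equivalence.
\item The map $\varkappa$ induces an equivalence $M^{\cdh}_{fr}(\cc Y)\simeq E(\cc Y)$ of presheaves on $Sch/B$.
\item The structure maps induce equivalences
$$M^{\cdh}_{fr}(\cc Y\wedge T^j)\simeq\Omega_TM^{\cdh}_{fr}(\cc Y\wedge T^{j+1}),\qquad j\geq0.$$
The restriction of $(M^{\cdh}_{fr}(\cc Y),M^{\cdh}_{fr}(\cc Y\wedge T),\ldots)$ to $Sm/B$ is a motivic $\Omega$-spectrum representing $\Sigma^\infty_T\cc Y$.
\end{enumerate}
\end{thm}

Formula \eqref{formula} is assertion (2) evaluated at $X\in Sm/B$. Next, extend $Y\mapsto M^{\cdh}_{fr}(Y)$ to a colimit preserving functor on pointed presheaves of spaces on $Sm/B$.

\begin{cor}\label{spaces}
For every pointed presheaf of spaces $\cc X$ on $Sm/B$ and every $X\in Sch/B$ there is a natural equivalence
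$$M^{\cdh}_{fr}(\cc X)(X)\simeq\map_{SH(X)}(\mathbf 1_X,\Sigma^\infty_T\cc X_X).$$
In particular:
\begin{enumerate}
\item $\Omega^\infty_T\Sigma^\infty_T\cc X\simeq\Omega^\infty_{S^1}M^{\cdh}_{fr}(\cc X)$ on $Sm/B$;
\item $M^{\cdh}_{fr}(\cc X)\simeq\Omega_{\bb G_m}M^{\cdh}_{fr}(\cc X\wedge\bb G_m)$;
\item for every smooth pair $(Y,U)$ there is a cofibre sequence
$$M^{\cdh}_{fr}(U)\to M^{\cdh}_{fr}(Y)\to M^{\cdh}_{fr}((Y,U)).$$
\end{enumerate}
\end{cor}

The next theorem shows that the change of topology is needed.

\begin{thm}\label{false}
Let $k$ be a field of characteristic zero, and let $\overline Y\subset\A^3_k$ be the normal surface $z^2=x^2y^2+x^5+y^5$. Consider the following two cases:
\begin{enumerate}
\item[(a)] $B=Y=\overline Y$;
\item[(b)] $B=\spec k[x,y]$ and $Y=\overline Y\cap\{z\neq0\}$.
\end{enumerate}
In both cases $Y$ is \'etale over $B$, and the map
$$\pi_{-2}M^{\nis}_{fr}(Y)(B)\to SH(B)(\mathbf 1_B,\Sigma^\infty_TY_+[2])$$
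induced by $\varkappa$ is not surjective.
\end{thm}

The next three sections prepare the proof of Theorem~\ref{main}, which is given in Section~\ref{proofmain}. Theorem~\ref{false} is proved in Section~\ref{prooffalse}.

\section{Sections with finite support}

Fix $n\geq0$. Let $\cc C$ be the category of pairs $(X,W)$, where $X\in Sch/B$ and $W\to\A^n_X$ is \'etale of finite presentation. A morphism $(X',W')\to(X,W)$ consists of a map $X'\to X$ and a map $W'\to W$ lying over $\A^n_{X'}\to\A^n_X$.

The coverings of $(X,W)$ are the Nisnevich coverings of $W$, with $X$ kept fixed. Thus the sheafification $aH$ of a presheaf $H$ on $\cc C$ is computed on the small Nisnevich site of $\A^n_X$, for each $X$ separately. As in (A), the functor $a$ preserves colimits of presheaves of spectra. We set
$$H^{\A^m}(X,W)=H(X\times\A^m,W\times\A^m),\qquad C_*H=|H^{\Delta^\bullet}|.$$
A presheaf $P$ on $Sch/B$ is regarded as the presheaf $(X,W)\mapsto P(W)$ on $\cc C$. This is compatible with Nisnevich sheafification.

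\begin{defs}
For a presheaf $H$ on $\cc C$ define a presheaf on $Sch/B$ by
$$\Gamma_c(H)(X)=\colim_{D\in\cc D_n(X)}\fib\bigl(aH(X,\A^n_X)\to aH(X,\A^n_X-D)\bigr).$$
If $H$ is a presheaf of pointed sets, the same formula defines a presheaf of pointed sets $\gamma_c(H)$. In that case we write $\Gamma^{set}_c(H)$ for the presheaf of spectra $\{\gamma_c(H\wedge S^m)\}_{m\geq0}$.
\end{defs}

The functor $\Gamma_c$ preserves colimits and inverts local equivalences. Let $H$ be a presheaf of pointed sets and $K$ a finite pointed set. The unit of the adjunction $(\Sigma^\infty,\Omega^\infty)$ gives a map
$$\gamma_c(H\wedge K)\to\Omega^\infty\Gamma_c(\Sigma^\infty H\wedge K)=\Omega^\infty(\Gamma_c(\Sigma^\infty H)\wedge K).$$
Applying it degreewise to $K=S^m$ and realizing, we obtain a natural map
$$\theta_H:\Gamma^{set}_c(H)\to\Gamma_c(\Sigma^\infty H).$$
By \eqref{voev} we have $\Gamma^{set}_c(\cc Y\wedge T^n)=\FR_n(\cc Y)$.

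An {\it $\A^1$-homotopy\/} between two maps $H\to H'$ is a map $H\to(H')^{\A^1}$ which restricts to them at $0$ and $1$. The same definition applies on $Sch/B$. The functor $C_*$ takes $\A^1$-homotopic maps to homotopic maps.

\begin{lem}\label{formal}
Let $u:H\to H'$ be a map of presheaves on $\cc C$ such that $C_*u$ is a local equivalence. Then $\Gamma_c(u)$ is a $C_*$-equivalence.
\end{lem}

\begin{proof}
The presheaf $(aH)^{\A^1}$ is a sheaf, so there is a natural map $a(H^{\A^1})\to(aH)^{\A^1}$. Together with $D\mapsto D\times\A^1$ it gives a natural map $\Gamma_c(H^{\A^1})\to\Gamma_c(H)^{\A^1}$ which is compatible with the restrictions to $0$ and $1$. Therefore $\Gamma_c$ preserves $\A^1$-homotopies.

Each map $H\to H^{\Delta^m}$ is an $\A^1$-homotopy equivalence, and so it is inverted by $C_*\Gamma_c$. This functor preserves colimits, hence it inverts $H\to C_*H$. Thus $C_*\Gamma_c(u)$ is identified with $C_*\Gamma_c(C_*u)$, which is an equivalence.
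\end{proof}

For a presheaf $P$ on $Sch/B$, the zero section $0\in\cc D_n(X)$ gives a map
$$\iota:\Omega^n_TL_{\nis}P\to\Gamma_c(P).$$

\begin{lem}\label{scaling}
The map $\iota$ is a $C_*$-equivalence.
\end{lem}

\begin{proof}
We may assume that $P$ is a Nisnevich sheaf and $n\geq1$. We may also restrict the colimit to those $D$ which contain $0$. Each $D$ is closed in $\bb P^n_X$. By excision, $\iota$ is the map from the fibre of $P(\bb P^n_X)\to N_0(X)$ to the fibre of $P(\bb P^n_X)\to N(X)$, where
$$N_0(X)=P(\bb P^n_X-0),\qquad N(X)=\colim_DP(\bb P^n_X-D).$$
It therefore suffices to show that restriction to the hyperplane at infinity $i:\bb P^{n-1}\to\bb P^n$ gives $\A^1$-homotopy equivalences from both $N_0$ and $N$ to $P(-\times\bb P^{n-1})$.

Let $q:\bb P^n-0\to\bb P^{n-1}$ be the projection. Then $i^*q^*$ is the identity. Consider
$$\mu:(\bb P^n-0)\times\A^1\to\bb P^n-0,\qquad([t_0:t],s)\mapsto[st_0:t].$$
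It is the identity at $s=1$ and equals $iq$ at $s=0$. This proves the claim for $N_0$.

For $D\in\cc D_n(X)$ containing $0$, let $D'$ be the image of the map $D\times\A^1\to\A^n_X\times\A^1$ given by $(d,s)\mapsto(sd,s)$. Then $D'\in\cc D_n(X\times\A^1)$, its formation commutes with base change, and $\mu$ maps the complement of $D'$ to the complement of $D$. So $\mu$ induces an $\A^1$-homotopy $N\to N^{\A^1}$ between $q^*i^*$ and the identity.
\end{proof}

\begin{constr}\label{kappa}
Put $P_n=\Sigma^\infty(\cc Y\wedge T^n)$. Since $C_*$ commutes with $\Omega^n_T$, Lemma~\ref{scaling} lets us define $\varkappa_n$ as the composite
$$\FR_n(\cc Y)\xrightarrow{\ \theta\ }\Gamma_c(P_n)\longrightarrow C_*\Gamma_c(P_n)\xleftarrow[\simeq]{\ C_*\iota\ }E_n(\cc Y).$$
Here $\theta$ sends a map of pointed sheaves $\Th(D)\to\cc Y\wedge T^n$ to its suspension spectrum, and $\iota$ includes the term $D=0$ in the colimit. Both commute with smash products. So the maps $\varkappa_n$ commute with the suspensions, which pass from $(n,D)$ to $(n+1,D\times0)$. They also commute with the structure maps, which pass from $\cc Y$ to $\cc Y\wedge T$.
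\end{constr}

\section{The moving lemma}\label{moving}

In this section and the next one, $B$ is noetherian of finite dimension.

Let $(X,W)\in\cc C$. The {\it support\/} $|f|$ of a $B$-morphism $f:W\to Y\times\A^n$ is the preimage of $(Y-U)\times0$. We call $f$ {\it good\/} if $|f|$ is quasi-finite over $X$. For a morphism $(X',W')\to(X,W)$ the map $W'\to W\times_XX'$ is \'etale, so pullback preserves goodness. Let
$$A^{\emptyset}\subset A^{qf}\subset A$$
be the presheaves of sets on $\cc C$ which consist of the maps with empty support, the good maps and all maps, respectively. Put
$$G=A^{qf}_+/A^{\emptyset}_+\ \subset\ F=A_+/A^{\emptyset}_+.$$
The sheafification of $F$ is $\cc Y\wedge T^n$. A section of $a(F\wedge K)$ which is trivial outside some $D\in\cc D_n(X)$ is locally given by maps whose support lies over $D$. Such maps are good. Hence
\begin{equation}\label{same}
\Gamma^{set}_c(G)=\Gamma^{set}_c(F)=\FR_n(\cc Y).
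\end{equation}

\begin{lem}\label{growth}
Let $R$ be a ring, let $W$ be an affine scheme \'etale over $\spec R[t_1,\ldots,t_n]$, and let $h_1,\ldots,h_n\in\cc O(W)$. For all large $N$ the subscheme of $W$ defined by the equations $t_i^N=h_i$, $1\leq i\leq n$, is quasi-finite over $R$.
\end{lem}

\begin{proof}
Let $w\in W$ and fix $i$. The value $h_i(w)$ is algebraic over the residue field of the image of $w$ in $\A^n_R$. So there are $a_0,\ldots,a_d\in R[t_1,\ldots,t_n]$ such that at $w$ we have
\begin{equation}\label{alg}
a_dh_i^d+\cdots+a_0=0,\qquad a_d\neq0.
\end{equation}
These conditions define a constructible subset of $W$. By compactness of the constructible topology, finitely many such relations suffice for all $w$ and $i$. Let $c$ bound the total degrees of the polynomials $a_j$ in them, and let $N>nc$.

Suppose that a geometric fibre of our subscheme contains an integral curve $C$. For a rational function $f$ on $C$ put $\deg f=\sum_v\max(0,-v(f))$, where $v$ runs over the points of the smooth projective model of $C$. One of the chosen relations \eqref{alg} holds at the generic point of $C$. If $v(h_i)<0$, it gives
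$$v(a_d)+d\,v(h_i)\geq\min_jv(a_j)+(d-1)\,v(h_i).$$
Therefore, for every $v$,
$$\max(0,-v(h_i))\leq v(a_d)-\min_jv(a_j)\leq v(a_d)+c\sum_l\max(0,-v(t_l)).$$
Since $\sum_vv(a_d)=0$, summing over $v$ gives $\deg h_i\leq c\sum_l\deg t_l$. Hence
$$N\sum_i\deg t_i=\sum_i\deg h_i\leq nc\sum_l\deg t_l.$$
It follows that every $t_i$ is constant on $C$. This is impossible, because $W$ is quasi-finite over $\A^n_R$.
\end{proof}

\begin{prop}[Moving lemma]\label{move}
The map $\Gamma_c(\Sigma^\infty G)\to\Gamma_c(\Sigma^\infty F)$ is a $C_*$-equivalence.
\end{prop}

\begin{proof}
Let $(X,W)\in\cc C$ be such that $W$ is affine and lies over an affine open of $X$. We claim that $C_*A^{qf}(X,W)\to C_*A(X,W)$ is a weak equivalence of simplicial sets. For this we may assume that $X$ is affine. We have
$$C_*A(X,W)=Y(W\times\Delta^\bullet)\times\cc O(W\times\Delta^\bullet)^n.$$
The second factor is a contractible simplicial abelian group. So it suffices to show that the projection $C_*A^{qf}(X,W)\to Y(W\times\Delta^\bullet)$ is a trivial Kan fibration.

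Suppose we are given $g:W\times\Delta^m\to Y$ and compatible maps from the faces of $W\times\Delta^m$ to $\A^n$, which together with $g$ are good on every face. By contractibility these maps extend to some $\psi:W\times\Delta^m\to\A^n$. Let $\delta=s_0\cdots s_m$ be the product of the barycentric coordinates on $\Delta^m$, and set
$$\varphi_i=\psi_i+\delta\,t_i^N,\qquad1\leq i\leq n.$$
Then $\varphi$ agrees with $\psi$ on the faces. So the support of $(g,\varphi)$ has finite fibres over the points of $X\times\Delta^m$ at which $\delta=0$. Over the remaining points it has finite fibres for large $N$, by Lemma~\ref{growth} with $R=\cc O(X\times\Delta^m)[1/\delta]$ and $h_i=-\psi_i/\delta$. Thus $(g,\varphi)$ is good, and the claim follows.

The presheaves $\Sigma^\infty G$ and $\Sigma^\infty F$ are the cofibres of the maps from $\Sigma^\infty A^\emptyset_+$ to $\Sigma^\infty A^{qf}_+$ and to $\Sigma^\infty A_+$. So the claim shows that $C_*\Sigma^\infty G\to C_*\Sigma^\infty F$ is an equivalence on Nisnevich stalks. It remains to apply Lemma~\ref{formal}.
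\end{proof}

\section{Framed correspondences over valuation rings}\label{valuation}

Let $V$ be a henselian valuation ring over $B$ with residue field $k_V$. \'Etale schemes, Nisnevich squares, morphisms to $Y\times\A^n$, finiteness and quasi-finiteness all descend along cofiltered limits. So the values at $V$ of $\Gamma^{set}_c(G)$ and $\Gamma_c(\Sigma^\infty G)$, in the sense of (B), are given by the same definitions on the small Nisnevich site of $\A^n_V$. In this section we work on that site.

\begin{lem}\label{closure}
Let $f:W\to Y\times\A^n$ be good over $V$. Then the image of $|f|$ in $\A^n_V$ lies in a finitely presented closed subscheme $Q\subset\A^n_V$ which is quasi-finite over $V$.
\end{lem}

\begin{proof}
Let $p\in V[t]$ be a polynomial with at least one unit coefficient. Then the subscheme $Q_p=\{p(t_1)=\cdots=p(t_n)=0\}$ is quasi-finite over $V$.

Let $w\in|f|$ lie over the prime $\mathfrak p\subset V$. The coordinates of $w$ are algebraic over the fraction field of $V/\mathfrak p$, so they are roots of a nonzero polynomial over $V/\mathfrak p$. This ring is a valuation ring, so we can divide the polynomial by a coefficient of least valuation. Lifting the result to $V[t]$, we find $p$ as above such that $w$ maps to $Q_p$.

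The set $|f|$ and the preimages of the $Q_p$ are constructible in $W$. Hence finitely many polynomials suffice for all $w$, and we can take $Q=Q_p$ for their product $p$.
\end{proof}

\begin{prop}\label{stalk}
The map $\theta_G:\Gamma^{set}_c(G)\to\Gamma_c(\Sigma^\infty G)$ is a cdh-local equivalence.
\end{prop}

\begin{proof}
By (C) it suffices to evaluate at $V$. For $Q$ as in Lemma~\ref{closure}, let $G^Q\subset G$ consist of the maps whose support lies over $Q$. The lemma says that $G$ is the filtered union of the $G^Q$.

Fix $Q$. Since $V$ is henselian, we have $Q=Q'\sqcup Q''$, where $Q'$ is finite over $V$ and $Q''$ has empty closed fibre. Let $D\in\cc D_n(\spec V)$ contain $Q'$. The intersection $D\cap Q''$ is finite over $V$ with empty closed fibre, so it is empty.

Let $\cc H$ be either the sheaf of pointed sets $a(G^Q\wedge K)$ or the sheaf of spectra $a\Sigma^\infty G^Q$. It is trivial on the small site of $\A^n_V-Q$. If $W$ is an \'etale neighbourhood of $D$ lying over $\A^n_V-Q''$, then $W-D$ lies over $\A^n_V-Q$. So excision gives
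$$\fib\bigl(\cc H(\A^n_V)\to\cc H(\A^n_V-D)\bigr)\simeq\fib\bigl(\cc H(W)\to\cc H(W-D)\bigr)=\cc H(W).$$
The scheme $D$ is a finite disjoint union of henselian local schemes. Hence the limit of these $W$ is the disjoint union of the henselizations of $\A^n_V$ at the closed points $x$ of $D$. The fibre above is therefore the finite product of the stalks $\cc H_x$. At the other closed points of $\A^n_{k_V}$ the stalks of $\cc H$ are trivial.

Now pass to the colimit over $D$ and $Q$. We find that restriction to stalks gives equivalences
$$\gamma_c(G\wedge K)(V)\simeq\colim_I\prod_{x\in I}(G_x\wedge K),\qquad\Gamma_c(\Sigma^\infty G)(V)\simeq\colim_I\prod_{x\in I}\Sigma^\infty G_x,$$
where $I$ runs over the finite sets of closed points of $\A^n_{k_V}$. The unit of $(\Sigma^\infty,\Omega^\infty)$ commutes with restriction to stalks. So $\theta_G(V)$ is the colimit of the maps
$$\Bigl\{\prod_{x\in I}(G_x\wedge S^m)\Bigr\}_{m\geq0}\longrightarrow\prod_{x\in I}\Sigma^\infty G_x$$
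given by the projections. These are stable equivalences, because finite products of spectra can be computed levelwise.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

By noetherian approximation, $\cc Y$ is the base change of a smooth pair over a scheme $B_0$ of finite type over $\bb Z$. The presheaves and maps of Construction~\ref{kappa} over $B$ are the extensions, in the sense of (B), of those over $B_0$. Since extension commutes with $C_*$ and $L_{\cdh}$, we may assume that $B=B_0$.

(1) We have $\Gamma_c(P_n)\simeq\Gamma_c(\Sigma^\infty F)$. By \eqref{same} and the naturality of $\theta$, the first map in Construction~\ref{kappa} factors as
$$\FR_n(\cc Y)=\Gamma^{set}_c(G)\xrightarrow{\ \theta_G\ }\Gamma_c(\Sigma^\infty G)\longrightarrow\Gamma_c(\Sigma^\infty F).$$
The left arrow is a cdh-local equivalence by Proposition~\ref{stalk}. The right arrow is a $C_*$-equivalence by Proposition~\ref{move}. The other maps in Construction~\ref{kappa} are also $C_*$-equivalences. By (A), the functor $C_*L_{\cdh}$ inverts all of them.

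(2) Passing to the colimit over $n$ in (1), we obtain $M^{\cdh}_{fr}(\cc Y)\simeq C_*L_{\cdh}E(\cc Y)$. By \eqref{E} and (D), the presheaf $E(\cc Y)$ is already an $\A^1$-invariant cdh sheaf. So the right hand side is $E(\cc Y)$.

(3) The map $\varkappa$ commutes with the structure maps. Hence (2) identifies the maps in question with the maps $E(\cc Y\wedge T^j)\to\Omega_TE(\cc Y\wedge T^{j+1})$ given by smashing with $T$. These are equivalences by \eqref{E}, because $T$ is invertible in $SH(X)$. Finally, on $Sm/B$ the sequence $\{E(\cc Y\wedge T^j)\}_{j\geq0}$ is the $\Omega$-spectrum associated with $\Sigma^\infty_T\cc Y$.\qed

\begin{proof}[Proof of Corollary~\ref{spaces}]
Both sides preserve colimits in $\cc X$, because $\mathbf 1_X$ is compact. They agree naturally on $\cc X=Y_+$ by Theorem~\ref{main}(2), and so they agree for all $\cc X$. The three properties hold for the right hand side. For the last one we also apply Theorem~\ref{main}(2) to the pair $(Y,U)$.
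\end{proof}

\section{Computing finitely iterated loop spectra}

In this section and the next one, $k$ is a field of characteristic zero. We recall a standard consequence of resolution of singularities.

\begin{lem}\label{res}
Let $P$ be a Nisnevich sheaf on $Sch/k$ whose restriction to $Sm/k$ is $\A^1$-invariant. Then $P\to L_{\cdh}P$ is an equivalence on $Sm/k$, and $L_{\cdh}P$ is $\A^1$-invariant.
\end{lem}

\begin{proof}
By~\cite[Theorem~3.2.29]{MV}, the sheaf $P$ takes the blow-up square of a smooth scheme along a smooth centre to a cartesian square. A Nisnevich sheaf with this property agrees with its cdh sheafification on smooth schemes (\cite[Section~4]{V4}, \cite[Section~3]{CHSW}). So the map of cdh sheaves $L_{\cdh}P\to(L_{\cdh}P)^{\A^1}$ is an equivalence on smooth schemes. By resolution and induction on the dimension, it is an equivalence everywhere.
\end{proof}

\begin{thm}\label{finite}
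For every smooth pair $\cc Y$ over $k$ and every $n\geq0$, the map $\varkappa_n$ induces an equivalence of presheaves on $Sm/k$
$$C_*L_{\nis}\FR_n(\cc Y)\simeq\Omega^n_TC_*L_{\nis}\Sigma^\infty(\cc Y\wedge T^n).$$
\end{thm}

\begin{proof}
Both sides are $\A^1$-invariant Nisnevich sheaves on $Sch/k$. By Lemma~\ref{res}, the functor $C_*L_{\cdh}$ does not change their values on smooth schemes. Now apply Theorem~\ref{main}(1).
\end{proof}

Thus framed correspondences of level $n$ model the functor $\Omega^n_T\Sigma^n_T$ on the $S^1$-suspension spectra of smooth pairs, much as configuration spaces of $\bb R^n$ model $\Omega^n\Sigma^n$ in topology.

\section{Proof of Theorem~\ref{false}}\label{prooffalse}

Let $p:\overline Y\to B$ be the identity in case (a) and the projection in case (b). In both cases $Y$ is open in $\overline Y$ and \'etale over $B$. We identify $E(Y)$ with $M^{\cdh}_{fr}(Y)$ by Theorem~\ref{main}.

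\smallskip
{\it Step 1: the geometry.} Put $d=x^2y^2+x^5+y^5$. The equations $d=d_x=d_y=0$ have only the solution $o=(0,0)$. So $\overline Y$ is a hypersurface with one singular point, and it is normal.

Let $\wt\A$ be the blow-up of $\A^2$ at $o$. Put $Y'=\overline Y\times_{\A^2}\wt\A$, and let $\nu:\wt Y\to Y'$ be the normalization. In the chart $y=xt$, $z=x^2w$, the surface $\wt Y$ is given by
$$w^2=t^2+x(1+t^5),$$
and the other chart is symmetric. Hence $\wt Y$ is smooth. Its fibre $C$ over $o$ consists of two copies of $\bb P^1$, namely $w=\pm t$, which meet at the two rational points $t=0$ and $t=\infty$. So $H^1_\tau(C,\bb Z)=\bb Z$ for both topologies.

On a normal variety the constant sheaf $\bb Z$ has no higher Nisnevich cohomology. By Lemma~\ref{res}, on a smooth variety it has no higher cdh cohomology either. The abstract blow-up square of $\wt Y\to\overline Y$ therefore gives
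$$H^2_{\cdh}(\overline Y,\bb Z)\cong H^1_{\cdh}(C,\bb Z)=\bb Z.$$
The map $\nu$ is finite, and it is an isomorphism away from the fibre of $Y'$ over $o$, whose reduction is $\bb P^1$. So on $Y'$ there is an exact sequence of Nisnevich sheaves
$$0\to\bb Z\to\nu_*\bb Z_{\wt Y}\oplus\bb Z_{\bb P^1}\to\nu_*\bb Z_C\to0.$$
Finite direct images are exact in the Nisnevich topology. Comparing the resulting long exact sequence with the cdh sequence of the abstract blow-up $\nu$, we obtain
\begin{equation}\label{H2}
H^2_{\nis}(Y',\bb Z)\cong H^2_{\cdh}(Y',\bb Z)\cong\bb Z.
\end{equation}

\smallskip
{\it Step 2: the degree.} Let $(Z,W,\varphi,g)\in Fr_n(X,Y)$, and give $Z$ the scheme structure defined by $\varphi$. It is finite over $X$ and is cut out by $n$ equations in a smooth $X$-scheme of relative dimension $n$. So it is flat over $X$. Since $Y$ is \'etale over $B$, the map $Z\to\overline Y_X$ induced by $g$ is finite and flat. Its rank is a locally constant function on $\overline Y_X$.

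This function is compatible with base change and with suspension, and it is additive for disjoint unions of supports. So we obtain a map $\deg:\FR(Y)\to p_*\bb Z$ to an Eilenberg--Mac~Lane spectrum. It induces compatible maps
$$\deg:M^\tau_{fr}(Y)(X)\to|R\Gamma_\tau(\overline Y_X\times\Delta^\bullet,\bb Z)|.$$
For $\tau=\cdh$ the target is $R\Gamma_{\cdh}(\overline Y_X,\bb Z)$ by Lemma~\ref{res}. For $\tau=\nis$ and $X=B$ the target is $\bb Z$ in degree zero, because $\overline Y\times\Delta^m$ is normal and connected.

Hence every class coming from $\pi_{-2}M^{\nis}_{fr}(Y)(B)$ has degree zero in $H^2_{\cdh}(\overline Y,\bb Z)$. It remains to find a class of nonzero degree in $\pi_{-2}M^{\cdh}_{fr}(Y)(B)$.

\smallskip
{\it Step 3: case} (a). The presheaf $\FR(Y)$ is connective, and $B$ has cdh cohomological dimension at most $2$. So
$$\pi_{-2}L_{\cdh}\FR(Y)(B)=H^2_{\cdh}(B,\pi_0\FR(Y)).$$
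The identity correspondence has degree one, so $\pi_0\FR(Y)\to\bb Z$ is an epimorphism of sheaves. Therefore this group surjects onto $H^2_{\cdh}(B,\bb Z)=\bb Z$, as required.

\smallskip
{\it Step 4: case} (b). The fibre of $Y$ over $o$ is empty. So $M^{\cdh}_{fr}(Y)$ vanishes on all schemes over $o$, and descent for the blow-up gives
\begin{equation}\label{blow}
M^{\cdh}_{fr}(Y)(B)\simeq M^{\cdh}_{fr}(Y)(\wt\A).
\end{equation}
We claim that the map $\pi_0\FR(Y)\to p_*\bb Z$ is surjective on the Nisnevich stalks over $\{d\neq0\}$. Let $X$ be henselian local with $d$ invertible. Then $Y_X=\overline Y_X$ is a finite \'etale subscheme of $\A^1_X$. Let $Z$ be one of its components. A Zariski neighbourhood of the graph $\{t=z\}$ in $\A^1\times Z$ is an \'etale neighbourhood of $Z$ in $\A^1_X$. The function $t-z$ and the projection to $Z$ define a framed correspondence of level one. Its degree is the characteristic function of $Z$, which proves the claim.

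Thus on the small Nisnevich site of $\wt\A$ the cokernel of $\pi_0\FR(Y)\to p_*\bb Z$ is supported on a curve, and so it has no $H^2$. As $\dim\wt\A=2$, the map
$$\pi_{-2}L_{\nis}\FR(Y)(\wt\A)=H^2_{\nis}(\wt\A,\pi_0\FR(Y))\to H^2_{\nis}(\wt\A,p_*\bb Z)=H^2_{\nis}(Y',\bb Z)$$
is surjective. By \eqref{H2} there is then a class in $\pi_{-2}M^{\cdh}_{fr}(Y)(\wt\A)$ whose degree in $H^2_{\cdh}(Y',\bb Z)$ is nonzero. By \eqref{blow} it is the pullback of a class over $B$. That class has nonzero degree in $H^2_{\cdh}(\overline Y,\bb Z)$.\qed

\section{Concluding remarks}

Theorem~\ref{false} also rules out the unstable form of the Nisnevich statement. The natural map
$$Fr(-,Y_+\wedge S^2)\to\Omega^\infty_T\Sigma^\infty_T(Y_+\wedge S^2)$$
factors through the motivic space $\Omega^\infty_{S^1}(M^{\nis}_{fr}(Y)[2])$. Its source is connected, but in both cases of the theorem it is not a motivic equivalence.

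Theorem~\ref{main} describes the infinite loop space as the zeroth space of a localized $S^1$-spectrum. We do not claim that this space is the unstable localization of the group completion of $Fr(-,Y)$. Nor do we reprove strict homotopy invariance, which over a field allows the Suslin complex to be taken before sheafification.

The Nisnevich version of \eqref{formula} holds over fields and fails over surfaces. Our argument leaves one case open.

\begin{quest}
Let $B$ be a Dedekind scheme and $Y\in Sm/B$. Is the map $M^{\nis}_{fr}(Y)\to M^{\cdh}_{fr}(Y)$ an equivalence on $Sm/B$?
\end{quest}

\end{document}
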